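# Rigidity of $C^{2+\eta}$ multicritical circle maps with arbitrary real critical exponents

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two $C^{2+\eta}$ multicritical circle maps with the same signature are $C^1$ conjugate, and that their renormalizations approach each other exponentially fast. The number of critical points, their real orders $\ell>1$ and the irrational rotation number are all arbitrary. For almost every rotation number the conjugacy is $C^{1+\alpha}$. The proof uses no complex dynamics. It rests on a positivity property of the integrated cross-ratio distortion of the conjugacy.

## 1. Introduction

Todd [T] showed that cross-ratio estimates control the iterates of $C^{2+\eta}$ unimodal maps with a critical point of any real order, with no Schwarzian derivative available. A central aim of such distortion theory is rigidity: combinatorics and critical orders should determine the small-scale geometry. For maps with critical points, real methods have so far supplied bounds, while rigidity has come from holomorphic dynamics. This has tied rigidity to integer critical orders and their perturbations. We remove that restriction for circle maps, in Todd's smoothness class.

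Let $\eta>0$ and $P_\ell(x)=x|x|^{\ell-1}$. A *$C^{2+\eta}$ multicritical circle map* is an orientation-preserving homeomorphism $f$ of $\mathbb R/\mathbb Z$ that is a local $C^{2+\eta}$ diffeomorphism outside a finite nonempty set $\mathrm{Cr}=\mathrm{Cr}(f)$. Near each $c\in\mathrm{Cr}$ we require $f=\psi\circ P_\ell\circ\phi$, where $\phi,\psi$ are increasing local $C^{2+\eta}$ diffeomorphisms and $\phi(c)=0$. The real number $\ell=\ell(c)>1$ is the *order* of $c$.

Two such maps $f,g$ with irrational rotation number have the *same signature* if there is an orientation-preserving homeomorphism $h$ with $hf=gh$ that maps $\mathrm{Cr}(f)$ onto $\mathrm{Cr}(g)$ and preserves orders. With one critical point, this just means that the rotation numbers and the orders agree.

### Previous results

* **One critical point of odd integer order.** For analytic maps, rigidity is due to de Faria–de Melo [FM], Yampolsky [Y], Khmelev–Yampolsky [KY] and Khanin–Teplinsky [KT]. Guarino–de Melo [GM] treated $C^3$ maps of bounded type. Guarino–Martens–de Melo [GMM] treated $C^4$ maps with any irrational rotation number.
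* **Non-integer order.** Gorbovickis–Yampolsky [GY1] proved rigidity for bounded type, analytic data and orders sufficiently close to odd integers.
* **Several critical points.** Rigidity is known for analytic maps of bounded type and for $C^3$ bi-cubic maps of bounded type [GY2]; see also [EG]. For general $C^3$ maps, Estevez–de Faria [EF] proved that $h$ is quasisymmetric. They conjectured that it is $C^1$, and $C^{1+\alpha}$ for bounded type [EF, Conjecture 6.1].

The introduction of [GMM] lists three open cases for a single critical point: $C^3$ maps of unbounded type, $C^{2+\eta}$ maps, and non-integer orders. The theorem below settles all three, and proves the smoothness conjectured in [EF].

### The result

We work with lifts to $\mathbb R$, and $[x,y]$ denotes the interval with endpoints $x,y$ in either order. Let $p_n/q_n$, $n\ge1$, be the convergents of the rotation number $\rho$. Put
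$$\theta_n=|q_n\rho-p_n|,\qquad T_n=f^{q_n}-p_n,\qquad I_n(x)=[x,T_nx],\qquad d_n(x)=|I_n(x)|.$$
The $n$-th renormalization of $f$ at $c$ is the pair of maps
$$z\mapsto \frac{T_j(c+z\,d_n(c))-c}{d_n(c)},\qquad j=n,\ n+1.$$

**Theorem.** *Let $f,g$ be $C^{2+\eta}$ multicritical circle maps with irrational rotation number and the same signature, and let $h$ be a conjugacy as above. There are $\alpha>0$ and $\lambda<1$ such that:*

1. *$h$ is a $C^1$ diffeomorphism.*
2. *$h(x)=h(c)+h'(c)(x-c)+O(|x-c|^{1+\alpha})$ at each critical point $c$.*
3. *The $n$-th renormalizations of $f$ at $c$ and of $g$ at $h(c)$ differ by $O(\lambda^n)$, uniformly on each bounded interval.*
4. *If $\log q_n=O(n)$, then $h$ is a $C^{1+\alpha}$ diffeomorphism. This covers bounded type and Lebesgue almost every rotation number.*

Some arithmetic condition in (4) is necessary, even for analytic maps [A]. The constants $\alpha,\lambda$ are allowed to depend on $f$ and $g$; we do not claim the universal exponent that is also asked for in [EF]. The proof uses injectivity of $f$, so it does not apply to unimodal maps.

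### Method

We integrate $\log\frac{h(x)-h(y)}{x-y}$ against truncations of the Liouville measure $dx\,dy/(x-y)^2$, and change variables by $f$. The total does not change. Away from the critical points the local change is summable over all scales, by the $C^{2+\eta}$ cross-ratio estimate. Near a critical point the change is positive, and it dominates the deviation of $h$ from a linear map. Hence that deviation is summable over scales. A slowly growing weight then gives exponential decay.

This argument, in Sections 4 and 5, is the main new ingredient. The functional is related to Bonahon's intersection form on Liouville currents [B]. Section 2 reproves the real bounds of Herman and Świątek [H, S] in our smoothness class. Section 3 gives a sharp form of Yoccoz's lemma on almost parabolic maps; compare [FM] and the appendix of [T]. The use of such asymptotics to obtain $C^1$ smoothness for every rotation number is an idea of [KT].

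**Conventions.** The constants $C$, and those implicit in $O,\lesssim,\asymp$, depend only on $f$, $g$ and fixed auxiliary choices. The number $\lambda<1$ may increase from line to line. The multiplicity of a family of intervals is counted on the circle.

## 2. Cross-ratios and real bounds

### Normal form

Decrease $\eta$ so that $\eta<\min(1,\ell-1)$ for all orders $\ell$. Let $\psi$ be an increasing local $C^{2+\eta}$ diffeomorphism fixing $0$. Then $P_\ell^{-1}\psi P_\ell$ is also one, because its derivative is the positive $C^{1+\eta}$ function $\psi'(y)(\psi(y)/y)^{1/\ell-1}$ evaluated at $y=P_\ell(x)$.

So, given any chart at $f(c)$, there is a chart at $c$ in which $f$ is exactly $P_\ell$. Choose these charts successively, treating $f(c)$ before $c$ when both are critical. This is possible because $f$ has no periodic points. After $C^{2+\eta}$ changes of coordinates we may therefore assume that
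$$f(c+x)=f(c)+P_\ell(x)\quad\text{for small }x$$
at every critical point, and likewise for $g$.

### Distortion

For an increasing map $\varphi$ put
$$[\varphi](x,y)=\frac{\varphi(x)-\varphi(y)}{x-y},\qquad \kappa_\varphi(x,y)=\log\frac{[\varphi](x,y)^2}{\varphi'(x)\varphi'(y)}.$$
We use $[\varphi]$ for arbitrary functions too. The quantity $\kappa$ is additive under composition and vanishes for Möbius maps. The pullback by $\varphi\times\varphi$ of the density $L(x,y)=(x-y)^{-2}$ is $e^{-\kappa_\varphi}L$.

If $x=c\pm e^{2t}$ and $y=c\pm e^{2s}$ are near $c$ and on the same side, then
$$\kappa_f(x,y)=k(t-s),\qquad k(\tau)=2\log\frac{\sinh\ell\tau}{\ell\sinh\tau}\ge0,\qquad |k'(\tau)|\lesssim|\tau|. \tag{2.1}$$

For a monotone quadruple $Q=(x_1,x_2,x_3,x_4)$ put
$$\chi(Q)=\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}.$$

**Lemma 1.**

(a) *If $[x,y]$ has bounded length and contains no critical point, then*
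$$-C|x-y|^{1+\eta}\le\kappa_f(x,y)\le C|x-y|^{1+\eta}+C\frac{|x-y|^2}{\operatorname{dist}([x,y],\mathrm{Cr})^2}.$$
*Outside a fixed neighbourhood of $\mathrm{Cr}$ the last term can be dropped.*

(b) *For intervals $J'\subset J$ we have $|fJ'|/|fJ|\lesssim|J'|/|J|$.*

(c) *If the convex hulls of $Q,fQ,\dots,f^{i-1}Q$ have bounded multiplicity, then $\chi(f^iQ)\lesssim\chi(Q)$.*

*Proof.* (a) Away from $\mathrm{Cr}$, both $\log[f](x,y)$ and $\frac12\log (f'(x)f'(y))$ equal $\log f'(\frac{x+y}2)+O(|x-y|^{1+\eta})$. Near a critical point use (2.1). In the remaining case $|x-y|\asymp1\asymp[f](x,y)$, and the bounds follow from the power law.

(b) The power law gives $\max_Jf'\lesssim|fJ|/|J|$.

(c) The $L$-mass of $[x_1,x_2]\times[x_3,x_4]$ is $\Lambda=-\log(1-\chi(Q))$. If the hull $J$ of $Q$ contains no critical point, then by (a) the map $f$ multiplies $\Lambda$ by at most $e^{C|J|}$. By concavity the same holds for $\chi=1-e^{-\Lambda}$. Only boundedly many hulls contain a critical point, and by (b) each of these contributes a bounded factor. ∎

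Every orbit of $f$ is ordered like an orbit of the rotation. Hence the intervals $f^iI_n(x)$, $0\le i<q_{n+1}$, have disjoint interiors, and the intervals $f^{-i}I_n(x)$, $0\le i<2q_{n+1}$, cover the circle. Put $r_n=d_{n+1}/d_n$.

**Lemma 2 (real bounds).**

(a) *$d_n(y)\asymp d_n(x)$ for $y\in I_n(x)$, and $d_n(y)\lesssim d_n(x)+|x-y|$ for all $x,y$.*

(b) *$d_n\lesssim\lambda^{n-j}d_j$ for $j\le n$.*

(c) *$r_n(f^ix)\lesssim r_n(x)$ for $0\le i\le q_{n+1}$, and $r_n(c)\asymp1$ for $c\in\mathrm{Cr}$.*

(d) *$T_n'\lesssim1$.*

(e) *Consider a family of intervals $J$ of bounded multiplicity, with $|J|\asymp d_n$ on $J$ and $\operatorname{dist}(J,\mathrm{Cr})\gtrsim|J|$. Then $\operatorname{dist}(J,c)\gtrsim d_n(c)$ for $c\in\mathrm{Cr}$, and $\sum_J|J|^2/\operatorname{dist}(J,\mathrm{Cr})^2\lesssim1$.*

*Proof.* (a) Write $T=T_n$, $d=d_n$ and $Q(x)=(T^{-1}x,x,Tx,T^2x)$. Then $\chi(Q(x))\gtrsim1$ if and only if $d(x)\lesssim\min(d(Tx),d(T^{-1}x))$.

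Let $z$ minimize $d$, so that $\chi(Q(z))\ge1/4$. Lemma 1(c) gives $\chi(Q(T^{-1}z))\gtrsim1$, hence $d(T^{-1}z)\lesssim d(z)$. For $y\in I_n(T^{-1}z)$ we get $d(y)\le d(T^{-1}z)+d(z)\lesssim\min d$, so $\chi(Q(y))\gtrsim1$. Every $x$ reaches this interval within $2q_{n+1}$ steps. By Lemma 1(c) again, $\chi(Q(x))\gtrsim1$ for all $x$. Thus $d\circ T\asymp d$.

For $y\in I_n(x)$ we have $d(y)\le d(x)+d(Tx)$ and $d(x)\le d(T^{-1}y)+d(y)$. This proves the first claim. If $y\notin[T^{-1}x,Tx]$, then $I_n(y)$ or $I_n(T^{-1}y)$ lies in $[x,y]$. This proves the second.

(b) The interval $I_n(x)$ contains $I_{n+1}(T_{n+1}^{-1}x)$, and also the adjacent intervals $I_{n+2}(x)$ and $I_{n+2}(T_{n+2}x)$. By (a), $d_{n+1}\lesssim d_n$ and $d_n\ge(1+C^{-1})d_{n+2}$.

(c) We have $r_n(x)\asymp\chi(T_{n+1}x,x,T_nx,T_n^2x)$, so the first claim follows from Lemma 1(c). It gives
$$r_n(c)\asymp r_n(T_{n+1}c)\lesssim r_n(fc)\asymp r_n(c)^\ell.$$
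Since $\ell>1$, we get $r_n(c)\gtrsim1$.

(d) Apply Lemma 1(c) with $i=q_n$ to $(x,x',T_nx,T_n^2x)$, and let $x'\to x$.

(e) The first claim follows from (a). Group the intervals according to the nearest critical point $c$ and an index $j\le n$ with $\operatorname{dist}(J,c)\asymp d_j(c)$. Each group has total length $\lesssim d_j(c)$. By (a) and (b), its members have length $\lesssim\lambda^{n-j}d_j(c)$. So the group contributes $O(\lambda^{n-j})$. ∎

By (b), $f$ has no wandering interval, so it is conjugate to the rotation. Let $\mu$ be its invariant measure, lifted to $\mathbb R$. Define the *level* of an interval, or of a pair of distinct points, by
$$\nu(J)=\#\{n\ge1:\theta_n\ge\mu(J)\},\qquad \nu(x,y)=\nu([x,y]).$$
The level is $f$-invariant. If $x\in J$ and $n=\nu(J)$, then Lemma 2(a) gives $d_{n+1}(x)\lesssim|J|$, and also $|J|\lesssim d_n(x)$ when $n\ge1$. With Lemma 2(b,c) this yields, for $J'\subset J$ with $|J|\le1$ and for $c\in\mathrm{Cr}$,
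$$\nu(J)\le C+C\log\frac1{|J|},\qquad 0\le\nu(J')-\nu(J)\le C+C\log\frac{|J|}{|J'|}, \tag{2.2}$$
$$\nu([c-r,c+r])\ge C^{-1}\log(1/r)-C. \tag{2.3}$$

## 3. Almost parabolic passages

A *bridge of level $n$* is an interval between consecutive critical points of $F=T_{n+1}$. These points include $q_{n+1}$ consecutive points of an orbit, so a bridge has $\mu$-measure at most $2\theta_n$.

Name its endpoints $z,z'$ so that $F$ moves $z$ towards $z'$. Put $y_j=F^jz$, and let $a$ be the largest index with $y_a$ in the bridge. Thus $a\le2\theta_n/\theta_{n+1}$. Write $\langle j\rangle=1+\min(j,a-j)$.

**Lemma 3.** *For $0\le j\le a$ and $x\in[y_j,y_{j+1}]$ we have $r_n(x)\asymp\langle j\rangle^{-2}$ and*
$$\log d_{n+1}(x)=\mathrm{const}-2\log\sin\frac{\pi(j+1)}{a+2}+O(\langle j\rangle^{-\eta}),$$
*where the constant term depends only on the bridge.*

*Proof.* Lemma 2(c) gives $r_n(z)\asymp1$, and then $r_n(f^iz)\gtrsim r_n(Fz)\asymp1$ for $0\le i\le q_{n+1}$. The same holds at $z'$. For bounded $a$ the lemma now follows from Lemma 2(a). So assume that $a$, and hence $n$, is large. By reflection assume $z<z'$.

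*Distortion.* Let $I=[y_1,y_{a-1}]$. The images under $f^i$ of the first two and the last two intervals $[y_j,y_{j+1}]$ in the bridge have length $\asymp|f^iI|$. So Lemma 2(e) applies to the family $f^iI$, $0\le i<q_{n+1}$. By Lemma 1(a), $|\kappa_{f^i}|\lesssim1$ on $I\times I$ for $i\le q_{n+1}$.

Rescale $\varphi=f^i|_I$ so that its domain and range have length $1$. Then $\varphi'(x)\varphi'(y)\asymp[\varphi](x,y)^2$. The points $y_1,y_2,y_{a-1}$ are at mutual distances $\asymp1$, and so are their images. Hence $\varphi'\asymp1$ at these three points. Comparing $x\ge y_2$ with $y_1$, and $x\le y_2$ with $y_{a-1}$, gives $\varphi'\asymp1$ on all of $I$.

From now on measure lengths in units of $|I|$. Then $F'\asymp1$ on $I$. Summing Lemma 1(a) again, now with bounded distortion, gives
$$-C\lambda^n|x-y|^{1+\eta}\le\kappa_F(x,y)\le C|x-y|^{1+\eta}\qquad(x,y\in I). \tag{3.1}$$

*Shape of $F$.* The displacement $d(x)=F(x)-x$ is $\asymp1$ at the ends of $I$, and its minimum $e$ on $I$ is at most $1/(a-2)$. So the minimum is attained at an interior point, which we take as origin. Then $F'(0)=1$. The function
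$$\psi(x)=\frac1x-\frac1{F(x)-F(0)}$$
extends continuously to $0$, and
$$\psi'(x)=\frac{\exp(-\kappa_F(0,x))-1}{x^2},\qquad d(x)-e=\psi(x)\,x^2\,[F](0,x),\qquad [F](0,x)=\frac1{1-x\psi(x)}.$$

By (3.1), $-C|x|^{\eta-1}\le\psi'(x)\le C\lambda^n|x|^{\eta-1}$. The second identity gives $\psi\gtrsim1$ at the right end of $I$, and $|\psi|\lesssim1$ at an end with $|x|\ge1/2$. Hence $\psi\asymp1$ on $I$, and $\psi(x)=b+O(|x|^\eta)$ with $b\asymp1$. With $p(x)=e+bx^2$ we obtain
$$\log d(x)=\log p(x)+O(|x|^\eta)\qquad(x\in I).$$

*Counting iterates.* Put $\Theta(x)=\int_{-\infty}^x dy/p(y)$, $A=\Theta(\infty)=\pi/\sqrt{eb}$ and $\Theta_j=\Theta(y_j)$. Then
$$p(x)=\frac e{\sin^2(\pi\Theta(x)/A)}. \tag{3.2}$$

Let $1\le j\le a-2$. On $[y_j,y_{j+1}]$ we have $p\asymp d(y_j)$ by Lemma 2(a). Also $|x|+|p'(x)|\lesssim\sqrt{p(x)}$. So on this interval both $\log p$ and $\log d$ equal $\log d(y_j)+O(p(y_j)^{\eta/2})$. Therefore
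$$\Theta_{j+1}-\Theta_j=\exp O(p(y_j)^{\eta/2}).$$

Since $\Theta_1\asymp1\asymp A-\Theta_{a-1}$, we get $\Theta_j\asymp j$ and $A-\Theta_j\asymp a-j$. By (3.2), $p(y_j)\asymp\langle j\rangle^{-2}$, which is the first claim. Summing the increments again gives
$$\Theta_j=j+O(j^{1-\eta}),\qquad A-\Theta_j=a-j+O((a-j)^{1-\eta}).$$
The function $\log\sin(\pi\Theta/A)$ is Lipschitz in $\log(\Theta/(A-\Theta))$, so (3.2) gives the second claim. The indices $j=0,a-1,a$ follow from Lemma 2(a). ∎

### Consequences for the conjugacy

Put $\phi_n(x)=\log[h](x,T_nx)$. When working near a critical point $c$, we translate coordinates so that $c,hc,fc,hfc$ are each at $0$. There we write
$$u(x)=\tfrac12\log\frac{h(x)}x,\qquad u_\pm(t)=u(\pm e^{2t}),\qquad H_\pm(t)=t+u_\pm(t),\qquad\delta=u_+-u_-.$$
Thus $h(\pm e^{2t})=\pm e^{2H_\pm(t)}$, and $H_\pm$ are increasing. For a pair with $|x|=e^{2t}$ and $|y|=e^{2s}$ put
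$$\tau=t-s,\qquad\sigma=\tau+u(x)-u(y).$$

**Corollary 4.**

(a) *$|\phi_{n+1}-\phi_n|\lesssim1$. On each bridge of level $n$ we have $\phi_{n+1}=\mathrm{const}+O(r_n^{\eta/2})$.*

(b) *$h$ and $h^{-1}$ are Hölder, with some exponent $\gamma\in(0,1)$.*

(c) *Near $c$ we have $|\delta|\lesssim1$, and $1+|\sigma|\asymp1+|\tau|$ for pairs on the same side of $c$.*

*Proof.* (a) The map $h$ sends bridges to bridges and preserves $a$ and $j$. Compare Lemma 3 for $f$ and for $g$.

(b) By (a), $|\phi_n|\lesssim n$. An interval $J$ of level $n$ is a union, with multiplicity at most two, of intervals $I_{n+1}(y)$. Hence $|\log(|hJ|/|J|)|\lesssim n+1$. By (2.2), $|hJ|\ge|J|^C$ for $|J|\le1/2$. Now exchange $f$ and $g$.

(c) If $x$ lies between $T_nc$ and $T_{n+2}c$, then $|x|\asymp d_n(c)$ and $|hx|\asymp|hI_n(c)|$. By Lemma 2(b,c), $C^{-(n-j)}\lesssim d_n(c)/d_j(c)\lesssim\lambda^{n-j}$ for $j\le n$, and likewise for $g$. Both claims follow. ∎

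## 4. Truncating the Liouville measure

All functions of two variables below are invariant under $(x,y)\mapsto(x+1,y+1)$, and global double integrals are taken over the quotient.

Call a symmetric continuous function $M$, compactly supported off the diagonal in this quotient, *balanced* if
$$\int M(x,y)\,dy=0=\int\frac{M(x,y)}{x-y}\,dy\qquad\text{for all }x.$$
For such $M$ and all bounded measurable periodic functions $b,v$, symmetry gives
$$\iint M(x,y)\big(b(x)+b(y)+[v](x,y)\big)\,dx\,dy=0. \tag{4.1}$$

**Lemma 5.** *There are smooth symmetric functions $m_n(x,y)$, $n\ge1$, with the following properties.*

(a) *$|m_n|\lesssim1$. Moreover $m_n=1$ if $|x-y|\le d_n(x)/C$, and $m_n=0$ if $|x-y|\ge Cd_n(x)$. In particular, $m_n=1$ for $n\le\nu(x,y)-C$ and $m_n=0$ for $n\ge\nu(x,y)+C$.*

(b) *$(m_n-m_{n+1})L$ is balanced.*

(c) *Put $\hat m_n(x,y)=m_n(fx,fy)$. For $x$ near $c\in\mathrm{Cr}$,*
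$$|\hat m_n-m_n|\lesssim|x-y|^2/|x-c|^2.$$
*For $x$ outside any fixed neighbourhood of $\mathrm{Cr}$, we have $|\hat m_n-m_n|\lesssim|x-y|^{1+\eta}$.*

*Proof.* Fix $c_0\in\mathrm{Cr}$, and let $\mathcal O_n\subset\mathbb R$ be the lift of $\{f^ic_0:1\le i\le q_{n+1}\}$. Its gaps have $\mu$-measure between $\theta_n$ and $2\theta_n$. So the length of a gap is comparable to $d_n$ at each of its points, and adjacent gaps are comparable.

Fix a smooth function $\beta$ that is positive on $(-1,1)$ and zero elsewhere. For a triple $\mathbf p=(p_1<p_2<p_3)$, let $X$ be the Möbius map sending it to $(-1,0,1)$. Put $w_{\mathbf p}=(\beta\circ X)/X'$ on $[p_1,p_3]$, and $w_{\mathbf p}=0$ elsewhere. Let $w_n$ be the sum of $w_{\mathbf p}$ over all consecutive triples in $\mathcal O_n$. Then
$$w_n\asymp d_n,\qquad|w_n^{(j)}|\le C_j\,d_n^{1-j}. \tag{4.2}$$

Fix a smooth $\Phi$ with $\Phi(z)=z/12$ for $z\le-1$ and $\Phi(z)=0$ for $z\ge0$. Define
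$$\Phi_n(x,y)=\Phi\Big(\log\frac{|x-y|}{\sqrt{w_n(x)w_n(y)}}\Big),\qquad m_n=(x-y)^4\,\partial_x^3\partial_y^3\big[(x-y)^2\Phi_n\big].$$

(a) We have $\partial_x^3\partial_y^3[(x-y)^2\log|x-y|]=12(x-y)^{-4}$. The same operator kills $(x-y)^2$ times any function of $x$ alone or of $y$ alone. So $m_n=1$ where the argument of $\Phi$ is below $-1$. This includes the region $|x-y|\le d_n(x)/C$, and we put $m_n=1$ on the diagonal.

If $m_n\ne0$, then $|x-y|^2\le w_n(x)w_n(y)$. Lemma 2(a) then gives $|x-y|\lesssim d_n(x)\asymp d_n(y)$. In the transition region all three lengths are comparable, so (4.2) bounds $m_n$. The statement about levels follows from Lemma 2(b).

(b) The function $\Phi_n-\Phi_{n+1}$ is smooth across the diagonal, because the logarithms cancel. Hence $(m_n-m_{n+1})L=(x-y)^2\partial_y^3G$, where $G$ is smooth and compactly supported in $y$. Three integrations by parts give both conditions.

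(c) We may assume that $|x-y|/\operatorname{dist}(x,\mathrm{Cr})$ is small, since otherwise boundedness suffices. If $|x-y|/d_n(x)$ is very small or very large, then by Lemma 1(b) so is $|fx-fy|/d_n(fx)$, and $\hat m_n=m_n$. The same holds with $x,y$ exchanged. So assume $|x-y|\asymp d_n(x)\asymp d_n(y)$.

The value $m_n(x,y)$ is a fixed smooth function of ten points: $x$, $y$, and the two nearest points of $\mathcal O_n$ on each side of each of them. After translating and rescaling by $|x-y|$, these configurations range over a compact subset of the domain of that function.

This function is invariant under increasing Möbius maps $A$ with no pole on the hull of the ten points. Indeed, $w_{A\mathbf p}\circ A=A'w_{\mathbf p}$ and $(Ax-Ay)^2=A'(x)A'(y)(x-y)^2$, so $\Phi_n$ is invariant. Invariance of $m_n$ then follows from Bol's identity
$$\big((v\circ A)/A'\big)'''=(A')^2\,v'''\circ A,$$
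applied in each variable.

The sets $\mathcal O_n$ and $f^{-1}\mathcal O_n$ differ only at $c_0$ and $T_{n+1}c_0$, modulo $1$. The hull of the ten points contains neither, since otherwise Lemma 2 would give $\operatorname{dist}(x,\mathrm{Cr})\lesssim|x-y|$. So $f$ maps the ten points for $(x,y)$ to the ten points for $(fx,fy)$.

Let $A$ be the Möbius map with the same $2$-jet as $f$ at $x$. Away from $\mathrm{Cr}$, Taylor's formula shows that $A^{-1}f$ moves the ten points by $O(|x-y|^{2+\eta})$. Near $c$, homogeneity of $P_\ell$ gives the bound $O(|x-y|^3/|x-c|^2)$. Dividing by the scale $|x-y|$ proves (c). ∎

## 5. The conjugacy at the critical points

**Proposition 6.** *At each critical point there is $u_\infty\in\mathbb R$ with $u(x)=u_\infty+O(|x|^\alpha)$ for some $\alpha>0$.*

Fix small intervals $V_c=(c-r_0,c+r_0)$ with the following properties. The tripled intervals $3V_c$ are disjoint, $f$ is a pure power on $3V_c$, and $g$ is a pure power on $h(3V_c)$. Moreover $m_1=\hat m_1=1$ on $V_c\times V_c$.

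### 5.1. An identity

Let $\zeta$ be a smooth cutoff equal to $1$ on each $V_c$ and supported in $\bigcup2V_c$. Define $v(x)=2\zeta(x)\,x\,u(x)$ in the local coordinate at each $c$, and $v=0$ elsewhere. Put
$$\hat v\circ f=f'v,\qquad b=\frac12\Big(\log\frac{g'\circ h}{f'}-v\frac{f''}{f'}\Big).$$
On $V_c$ both terms in the bracket equal $2(\ell-1)u$, so $b=0$ there. The functions $v,\hat v,b$ are bounded. Define
$$B=\log[h]-[v],\qquad \hat B(x,y)=\log[h](fx,fy)-[\hat v](fx,fy)-b(x)-b(y),$$
and let $\hat L=f'(x)f'(y)/(fx-fy)^2$. Then for every $n$,
$$\iint\Big((\hat m_n-\hat m_{n+1})\hat B\hat L-(m_n-m_{n+1})BL\Big)dx\,dy=0. \tag{5.1}$$
Indeed, by (4.1) and the change of variables $f\times f$, each of the two terms integrates to $\iint(m_n-m_{n+1})L\log[h]$.

Let $\epsilon>0$ be small and let $N\ge1$. **From now on, constants are independent of $\epsilon$ and $N$.** Put
$$W_n=e^{\epsilon\min(n,\,2N-n)},\qquad W(x,y)=W_{\nu(x,y)},\qquad m=\sum_{n\ge1}W_n(m_n-m_{n+1}),$$
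and $\hat m(x,y)=m(fx,fy)$. The weight $W$ is $f$-invariant.

Only the terms with $|n-\nu|\le C$ contribute to $m$ and $\hat m$. So $|m|,|\hat m|\lesssim W$, and $|\hat m-m|$ is at most $CW$ times the bound in Lemma 5(c).

On $V_c\times V_c$ we have $m=W+\sum(W_n-W)(m_n-m_{n+1})$, and similarly for $\hat m$. This gains a factor $\epsilon$:
$$m,\ \hat m=W(1+O(\epsilon)),\qquad|\hat m-m|\lesssim\epsilon W|x-y|^2/|x|^2. \tag{5.2}$$

Multiplying (5.1) by $W_n$ and summing gives
$$\iint\Xi\,dx\,dy=0,\qquad\Xi=\hat m\hat B\hat L-mBL=m(\hat B\hat L-BL)+(\hat m-m)\hat B\hat L. \tag{5.3}$$
We justify the interchange of sum and integral at the end of §5.3.

### 5.2. Away from the critical points

We claim that, for small $\epsilon$, the integral of $|\Xi|$ outside $\bigcup V_c\times V_c$ is $O(1)$.

Write $l=|x-y|$ and $l'=|hx-hy|$. Pairs with $l\ge r_0/2$ contribute $O(1)$, since there $\Xi$ is bounded and has bounded support. The remaining pairs stay at distance at least $r_0/2$ from $\mathrm{Cr}$. From $hf=gh$ we get
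$$\log[h](fx,fy)-\log[h](x,y)=\log[g](hx,hy)-\log[f](x,y).$$
Also $[\hat v](fx,fy)-[v](x,y)=(v(x)\partial_x+v(y)\partial_y)\log[f]$. Therefore
$$2(\hat B-B)=\kappa_g(hx,hy)-\kappa_f(x,y)-(v(x)\partial_x+v(y)\partial_y)\kappa_f.$$

By (2.1), the last term is either zero or $k'(\tau)\big((\zeta u)(x)-(\zeta u)(y)\big)=O(l(l+l'))$. Hence
$$|\hat B-B|\lesssim(l+l')^{1+\eta},\qquad|B|\lesssim|\log l|+l'/l,\qquad|\hat m\hat L-mL|\lesssim Wl^{\eta-1}.$$

We have $l'\lesssim l^\gamma$, and $W\lesssim l^{-C\epsilon}$ by (2.2). Thus
$$|\Xi|\lesssim l^{\gamma\eta/2-C\epsilon-2}(l+l').$$
Since $\int_0^1(h(x+l)-h(x))\,dx=l$, the integral is at most $C\int_0^1l^{\gamma\eta/2-C\epsilon-1}dl=O(1)$. This proves the claim.

### 5.3. Near a critical point

On $V_c\times V_c$ use the variables $t,s<t_0=\frac12\log r_0$. There are four quadrants, according to the signs of $x$ and $y$. Put
$$S_a(p)=\frac{a^2}{\sinh^2ap},\qquad\Gamma_a(p)=\frac{a^2}{\cosh^2ap}.$$

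For $x,y$ on the same side, $|x-y|=2e^{t+s}\sinh|\tau|$. Hence
$$\log[h]=u(x)+u(y)+\log\frac{\sinh\sigma}{\sinh\tau},\qquad[v]=u(x)+u(y)+(\sigma-\tau)\coth\tau.$$
So $B$ is the first-order Taylor remainder of $\log|\sinh|$ at $\tau$. For opposite sides, replace $\sinh,\coth$ by $\cosh,\tanh$. Applying $f$ multiplies $t,s,u$ by $\ell$. We obtain the following table, in which the densities are taken with respect to $dt\,ds$.

| | $L$ | $\hat L$ | $B$ | $\hat B$ |
|---|---|---|---|---|
| same side | $S_1(\tau)$ | $S_\ell(\tau)$ | $-\int_\tau^\sigma(\sigma-p)S_1(p)\,dp$ | $-\int_\tau^\sigma(\sigma-p)S_\ell(p)\,dp$ |
| opposite sides | $\Gamma_1(\tau)$ | $\Gamma_\ell(\tau)$ | $\int_\tau^\sigma(\sigma-p)\Gamma_1(p)\,dp$ | $\int_\tau^\sigma(\sigma-p)\Gamma_\ell(p)\,dp$ |

Thus $\hat B\hat L-BL$ equals $G_{\rm s}(\tau,\sigma)$ on the same side and $G_{\rm o}(\tau,\sigma)$ on opposite sides, where
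$$G_\bullet(\tau,\sigma)=\int_\tau^\sigma(\sigma-p)J_\bullet(\tau,p)\,dp,$$
$$J_{\rm s}=S_1(\tau)S_1(p)-S_\ell(\tau)S_\ell(p),\qquad J_{\rm o}=\Gamma_\ell(\tau)\Gamma_\ell(p)-\Gamma_1(\tau)\Gamma_1(p).$$
The functional $\int_\tau^\sigma(\sigma-p)(\cdot)\,dp$ is positive for either order of $\tau$ and $\sigma$. The kernel $J_{\rm o}$ changes sign, but the next lemma compensates for this.

**Lemma 7 (positivity).**

(a) *$J_{\rm s}+J_{\rm o}>0$ for $\tau,p\ne0$. For bounded $\tau,p$, both $J_{\rm s}$ and $J_{\rm s}+J_{\rm o}$ are $\asymp\tau^{-2}+p^{-2}$.*

(b) *The function $J_{\rm o}$ on $\mathbb R^2$ and the function $\Gamma_\ell*\Gamma_\ell-\Gamma_1*\Gamma_1$ on $\mathbb R$ have strictly positive Fourier transforms.*

*Proof.* (a) Differentiation in $a$ shows that $J_{\rm s}+J_{\rm o}$ is the integral over $1\le a\le\ell$ of
$$\frac2a\Big[S_a(\tau)S_a(p)\,(a\tau\coth a\tau+ap\coth ap-2)+\Gamma_a(\tau)\Gamma_a(p)\,(2-a\tau\tanh a\tau-ap\tanh ap)\Big].$$
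This is positive, because $S_a>\Gamma_a$ and $z\coth z>\max(1,z\tanh z)$ for $z\neq0$.

The function $S_1-S_\ell$ is continuous and positive, with value $(\ell^2-1)/3$ at $0$. Since
$$J_{\rm s}=(S_1-S_\ell)(\tau)\,S_1(p)+S_\ell(\tau)\,(S_1-S_\ell)(p),$$
the estimate for $J_{\rm s}$ follows. The estimate for the sum follows near the axes because $J_{\rm o}$ is bounded, and elsewhere by positivity and compactness.

(b) The Fourier transform of $\Gamma_a$ is $\pi\xi/\sinh(\pi\xi/2a)$. It is positive and strictly increasing in $a$. ∎

By Corollary 4(c), we can fix $K\ge1$ such that same-side pairs with $|\tau|\ge K$ have $|\sigma|\ge1$. Call the set of same-side pairs with $|\tau|\le K$ the *band*. On the band $\sigma$ is bounded, and we define
$$E=\int_\tau^\sigma(\sigma-p)(\tau^{-2}+p^{-2})\,dp=\frac12\Big(\frac{\sigma^2}{\tau^2}-1\Big)-\log\frac\sigma\tau\ \ge\ \frac{(\sigma-\tau)^2}{2\tau^2}.$$

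Let $\omega(t)$ be the square root of $W(-e^{2t},e^{2t})$, and let $\Omega=\omega(t)\omega(s)$. Apply (2.2) inside the interval $[-r,r]$, where $r=\max(|x|,|y|)$. This gives
$$\Big|\log\frac{\omega(t)}{\omega(s)}\Big|\lesssim\epsilon(1+|\tau|),\qquad\Big|\log\frac W\Omega\Big|\lesssim\begin{cases}\epsilon(1+|\log|\tau||)&\text{on the band},\\ \epsilon(1+|\tau|)&\text{off the band}.\end{cases} \tag{5.4}$$

The quantities we want to bound are
$$\mathcal G=\iint_{\rm band}WE\,dt\,ds,\qquad\mathcal H=\int_{-\infty}^{t_0}\omega^2\delta^2\,dt.$$

*Both are finite for fixed $\epsilon$ and $N$.* Consider the part of the band where $j\le|t|\le j+1$. There Corollary 4 gives
$$e^{-Cj}|\tau|^{1/\gamma}\lesssim|\sigma|\lesssim\min(1,e^{Cj}|\tau|^\gamma).$$
For fixed $\tau$, monotonicity of $H_\pm$ gives $\int|\sigma|\,dt\lesssim|\tau|$ over this range of $t$. Hence the integral of $E$ over this part is at most
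$$C\int_0^K\Big(\frac{\min(1,e^{Cj}\tau^\gamma)}\tau+1+j+|\log\tau|\Big)d\tau\lesssim1+j.$$
On the other hand $W\le e^{2\epsilon N-\epsilon\nu}$. By (2.3), $W$ on the band and $\omega$ both decay exponentially in $|t|$. Since $\delta$ is bounded, $\mathcal G$ and $\mathcal H$ are finite.

*They control distant pairs.* For small $\epsilon$,
$$\iint_{\rm same}\Omega e^{-|\tau|}(\sigma-\tau)^2\lesssim\mathcal G,\qquad\iint_{\rm opposite}\Omega e^{-|\tau|}(\sigma-\tau)^2\lesssim\mathcal G+\mathcal H. \tag{5.5}$$
For $|\tau|\le1$, the first bound follows from (5.4) and $(\sigma-\tau)^2\le2\tau^2E$. For $j-1<|\tau|\le j$ with $j\ge2$, divide $[s,t]$ into $j$ equal steps, each of length in $(1/2,1]$. Apply Cauchy–Schwarz to the increments of $u_\pm$ and use (5.4). This range then contributes at most $Cj^3e^{C\epsilon j-j}\mathcal G$, which is summable in $j$. The second bound follows from the first and from
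$$u_+(t)-u_-(s)=\delta(t)+u_-(t)-u_-(s).$$

*The size of $\Xi$.* On the band we have $G_{\rm s}\asymp E$, $|\hat B|\le E$, $\hat L\le\tau^{-2}$ and $|x-y|/|x|\asymp|\tau|$. By (5.2), the density of $\Xi$ with respect to $dt\,ds$ satisfies
$$\Xi=WG_{\rm s}+O(\epsilon WE)\qquad\text{on the band}. \tag{5.6}$$
Off the band we have $|B|+|\hat B|\lesssim(\sigma-\tau)^2$ and $L+\hat L\lesssim e^{-2|\tau|}$. By (5.2) and (5.4),
$$\Xi=\Omega G_\bullet+O\big(\epsilon\,\Omega e^{-|\tau|}(\sigma-\tau)^2\big)\qquad\text{off the band}, \tag{5.7}$$
where $G_\bullet$ is $G_{\rm s}$ or $G_{\rm o}$ according to the quadrant.

We can now justify (5.3). At each pair, only boundedly many of the weighted integrands from (5.1) are nonzero. Each is $O(WE)$ on the band and $O(\Omega e^{-|\tau|}(\sigma-\tau)^2)$ on the rest of $V_c\times V_c$. Elsewhere each satisfies the bounds of §5.2. So dominated convergence applies.

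### 5.4. The lower bound

Let $\sigma_{ij}=H_i(t)-H_j(s)$ for $i,j\in\{+,-\}$. Since $\partial_\sigma^2G_{\rm o}=J_{\rm o}$, we have the identity
$$G_{\rm o}(\tau,\sigma_{+-})+G_{\rm o}(\tau,\sigma_{-+})=G_{\rm o}(\tau,\sigma_{++})+G_{\rm o}(\tau,\sigma_{--})+R(t,s),$$
where
$$R(t,s)=\int_{H_-(t)}^{H_+(t)}\int_{H_-(s)}^{H_+(s)}J_{\rm o}(t-s,p-q)\,dq\,dp.$$

We use this identity to move the opposite-side terms to the same-side quadrants. Off the band, the resulting main term is $\Omega(G_{\rm s}+G_{\rm o})$, which is nonnegative by Lemma 7(a). On the band it is $WG_{\rm s}+\Omega G_{\rm o}$. There $|G_{\rm o}|\lesssim\tau^2E$, so by (5.4) and Lemma 7(a),
$$WG_{\rm s}+\Omega G_{\rm o}=W(G_{\rm s}+G_{\rm o})+O(\epsilon WE)\ge(C^{-1}-C\epsilon)WE.$$
Together with (5.5)–(5.7), this gives
$$\iint_{V_c\times V_c}\Xi\ \ge\ C^{-1}\mathcal G+\mathcal P-C\epsilon(\mathcal G+\mathcal H),\qquad\mathcal P=\iint_{t,s<t_0}\Omega R\,dt\,ds. \tag{5.8}$$

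**Claim.** *$\mathcal P\ge0$ and $\mathcal H\lesssim\mathcal P+\mathcal G+1$.*

Let $\Psi(t,p)=\omega(t)\operatorname{sgn}\delta(t)$ when $t<t_0$ and $p$ lies between $H_-(t)$ and $H_+(t)$. Let $\Psi=0$ otherwise. Then $\Psi\in L^1\cap L^2(\mathbb R^2)$ and $\mathcal P=\langle\Psi,J_{\rm o}*\Psi\rangle$. So $\mathcal P\ge0$ by Lemma 7(b).

For the second assertion, compare $R$ with
$$R_0(t,\tau)=\int_0^{\delta(t)}\int_0^{\delta(t)}J_{\rm o}(\tau,\tau+p-q)\,dq\,dp.$$
This is what $R$ becomes when $u_\pm(s)$ are replaced by $u_\pm(t)$. Since $|J_{\rm o}(\tau,\cdot)|\lesssim e^{-2|\tau|}$,
$$|R_0|\lesssim e^{-2|\tau|}\delta(t)^2,\qquad|R-R_0|\lesssim e^{-2|\tau|}|\delta(t)|\sum_\pm|u_\pm(t)-u_\pm(s)|.$$

We make three successive changes in $\mathcal P$.

* Replacing $R$ by $R_0$ costs $O(\sqrt{\mathcal G\mathcal H})$, by Cauchy–Schwarz, (5.4) and (5.5).
* Replacing $\Omega$ by $\omega(t)^2$ costs $O(\epsilon\mathcal H)$, by (5.4).
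* Extending the $s$-integral to $\mathbb R$ costs at most $C\int_{-\infty}^{t_0}\omega(t)^2e^{-2(t_0-t)}dt$. This is $O(1)$, because $\omega(t)^2\lesssim e^{C\epsilon|t|}$ by (2.2).

Let $\Upsilon>0$ be the Fourier transform of $\Gamma_\ell*\Gamma_\ell-\Gamma_1*\Gamma_1$. Since $\delta$ is bounded,
$$\int_{\mathbb R}R_0(t,\tau)\,d\tau=\frac1{2\pi}\int_{\mathbb R}\Upsilon(\xi)\,\frac{4\sin^2(\xi\delta(t)/2)}{\xi^2}\,d\xi\gtrsim\delta(t)^2.$$
Hence $\mathcal P\ge(C^{-1}-C\epsilon)\mathcal H-C\sqrt{\mathcal G\mathcal H}-C$. For small $\epsilon$ this proves the claim.

### 5.5. Proof of Proposition 6

Fix $\epsilon$ small enough. By (5.8) and the claim,
$$\iint_{V_c\times V_c}\Xi\ge C^{-1}(\mathcal G+\mathcal H)-C$$
at every critical point. The total integral of $\Xi$ is zero by (5.3), and the rest of the domain contributes $O(1)$ by §5.2. Therefore $\mathcal G+\mathcal H\le C$ at every critical point, uniformly in $N$.

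Let $N\to\infty$, so that $W$ increases to $e^{\epsilon\nu}$. By (2.3) there is $\beta>0$ with
$$\sum_\pm\iint_{|t-s|\le1}e^{\beta|t|}\big(u_\pm(t)-u_\pm(s)\big)^2dt\,ds+\int e^{\beta|t|}\big(u_+(t)-u_-(t)\big)^2dt<\infty.$$

The first term shows that the variance of $u_\pm$ on $[t,t+1]$ is $O(e^{-\beta|t|})$. Comparing intervals that overlap by half, we see that the means converge exponentially fast as $t\to-\infty$. The second term shows that the two limits agree. Call the common limit $u_\infty$. Then
$$\int_{t-1}^{t+1}(u_\pm-u_\infty)^2\lesssim e^{-\beta|t|}.$$

Finally, let $z=\min(1,|u_\pm(t)-u_\infty|)$. Since $t+u_\pm(t)$ is increasing, $|u_\pm-u_\infty|\ge z/2$ on an interval of length $z/2$ adjacent to $t$. Hence $z^3\lesssim e^{-\beta|t|}$. ∎

## 6. Proof of the Theorem

### Parts (2) and (3)

Part (2) is Proposition 6, with $h'(c)=e^{2u_\infty}>0$. Both (2) and the bound in Lemma 2(d) are unaffected by our initial changes of coordinates.

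By (2), the maps
$$h_n(z)=\frac{h(c+z\,d_n(c))-h(c)}{|hI_n(c)|}$$
equal $z+O(\lambda^n)$ on bounded intervals. They conjugate the renormalizations of $f$ to those of $g$. By Lemma 2, these renormalizations are uniformly Lipschitz and uniformly bounded at $0$. This proves (3).

### Part (1)

Let $U_n(x)=[T_n^{-3}x,T_n^3x]$, and take $n$ large.

**Step 1: $h$ is nearly Möbius.** *Let $A_n$ be the Möbius map that agrees with $h$ at $x$ and at the endpoints $p,p'$ of $U=U_n(x)$. There is $\lambda_1<1$ such that $|h-A_n|\lesssim\lambda_1^n|hU|$ on $U$.*

First, $u$ is Hölder on $V_c$. Indeed, Corollary 4 gives $|u(y)-u(y')|\lesssim|y|^{-C}|y-y'|^\gamma$ when $|y-y'|\le|y|/2$. Use this when $|y|$ exceeds a suitable small power of $|y-y'|$, and use Proposition 6 otherwise.

Let $i\ge0$ be the first time with $\operatorname{dist}(f^iU,\mathrm{Cr})\le|f^iU|$. Then $i\le2q_{n+1}$, and Lemma 2(e) applies to the intervals $f^jU$, $j<i$. So $|\kappa_{f^i}|\lesssim1$ on $U\times U$. We claim that
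$$\sum_{j<i}\ \sup_{y,y'\in f^jU}|\kappa_g(hy,hy')-\kappa_f(y,y')|\lesssim\lambda^n. \tag{6.1}$$

If $f^jU$ is not contained in any $V_c$, its term is $O(|f^jU|^{1+\eta}+|hf^jU|^{1+\eta})$. These terms sum to $O(\lambda^n)$.

If $f^jU\subset V_c$, then (2.1) gives
$$|k(\sigma)-k(\tau)|\lesssim(|\sigma|+|\tau|)\,|u(y)-u(y')|\lesssim(|\sigma|+|\tau|)\lambda^n.$$
These intervals and their $h$-images have bounded multiplicity, and they stay at distance at least $e^{-Cn}$ from the critical points. So their lengths in logarithmic coordinates sum to $O(n)$. This proves (6.1).

For $y$ in the interior of $U$, define $X_0\in(0,1)$ by
$$\operatorname{logit}X_0:=\log\frac{X_0}{1-X_0}=\log\frac{|y-p|\,|x-p'|}{|y-p'|\,|x-p|}.$$
Define $X_j$ and $\tilde X_j$ in the same way from the images of the four points under $f^j$ and $hf^j$. A map $\varphi$ changes this logarithmic cross-ratio by a signed sum of four values of $\frac12\kappa_\varphi$. Hence
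$$\operatorname{logit}X_0=\operatorname{logit}X_i+z,\qquad\operatorname{logit}\tilde X_0=\operatorname{logit}\tilde X_i+z+O(\lambda^n),\qquad z=O(1).$$

The three base points are comparably spaced at every time, for both maps. At time $i$, part (2) therefore gives $\tilde X_i-X_i=O(\lambda^n)$. A bounded shift of the logit is a uniformly Lipschitz map of $(0,1)$. So $\tilde X_0-X_0=O(\lambda^n)$, which proves Step 1.

**Step 2: $h$ is nearly affine.** *On $U_n(x)$, the map $h$ differs from an affine map by $O(\lambda^n|hU_n(x)|)$.*

We suppress $x$ from the notation. Comparable spacing gives $A_j'\asymp|hU_j|/|U_j|$ on $U_j$, and
$$\mathcal N_j:=|U_j|\max_{U_j}|A_j''/A_j'|\lesssim1.$$
We also have
$$\mathcal N_{j+1}\lesssim r_j^{\eta/2}+\lambda_1^j. \tag{6.2}$$

To see this, we may assume that $r_j$ is small and $j$ is large. Put $F=T_{j+1}$ and $A=A_{j+1}$. By Lemma 3, $x$ and $Fx$ lie in the same bridge of level $j$. Corollary 4(a) gives $\phi_{j+1}(Fx)-\phi_{j+1}(x)=O(r_j^{\eta/2})$. By Step 1, this difference equals, up to $O(\lambda_1^j)$,
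$$\log\frac{[A](Fx,F^2x)}{[A](x,Fx)}=\frac12\log\frac{A'(F^2x)}{A'(x)}.$$
The last quantity has modulus $\asymp\mathcal N_{j+1}$, because $A''/A'$ has constant sign and comparable size throughout $U_{j+1}$. This proves (6.2).

For $j\le n$, approximate $h$ on $U_n\subset U_j$ by the tangent line of $A_j$ at $x$. Relative to the length of the affine image of $U_n$, the error is
$$\lesssim\mathcal N_j\,\frac{d_n}{d_j}+\lambda_1^j\,\frac{d_j}{d_n}. \tag{6.3}$$

Let $R=e^{\beta n}$, with $\beta>0$ so small that $d_{\lceil n/2\rceil}>Rd_n$ and $R^3\lambda_1^{n/2}\le1$ for large $n$. Let $j<n$ be the largest index with $d_j>Rd_n$. Then $j\ge n/2$.

* If $d_j\le R^2d_n$, then (6.3) is $O(1/R)$.
* Otherwise $d_{j+1}\le Rd_n<d_j/R$, so $r_j<1/R$. Use (6.3) with index $j+1$. By (6.2), the error is $O(R^{-\eta/2})$.

This proves Step 2.

**Step 3: convergence of $\phi_n$.** Step 2 and the bound $|\phi_{n+1}-\phi_n|\lesssim1$ give $\lambda_2<1$ with
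$$|\phi_n(x)-\phi_n(y)|\lesssim\lambda_2^n\quad\text{if }\mu[x,y]\le2\theta_n,\qquad|\phi_{n+1}(x)-\phi_n(x)|\lesssim\frac{\lambda_2^n}{r_n(x)}. \tag{6.4}$$

If $r_n(x)\ge\lambda_2^{n/2}$, the last bound is exponentially small. Otherwise, since $r_n\asymp1$ at the ends of a bridge, there is $x'$ in the bridge of $x$ with $r_n(x')=\lambda_2^{n/2}$. Corollary 4(a) gives
$$|\phi_{n+1}(x)-\phi_{n+1}(x')|\lesssim\lambda_2^{n\eta/4},$$
and (6.4) compares $\phi_{n+1}(x')$ with $\phi_n(x')$, and $\phi_n(x')$ with $\phi_n(x)$.

In both cases $|\phi_{n+1}(x)-\phi_n(x)|\lesssim\lambda^n$, uniformly in $x$. So $\phi_n$ converges uniformly and exponentially fast to a continuous function $\phi$.

Tile an interval $[x,y]$, up to a remainder of length $O(\lambda^n)$, by consecutive intervals $I_n(\cdot)$. Letting $n\to\infty$ gives
$$h(y)-h(x)=\int_x^ye^{\phi}.$$
Thus $h$ is a $C^1$ diffeomorphism, which proves (1).

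### Part (4)

By (6.4) and Step 3, $|\phi(x)-\phi(y)|\lesssim\lambda^{\nu(x,y)}$. Lemma 3 gives $r_n\gtrsim(\theta_{n+1}/\theta_n)^2$, so
$$d_n\gtrsim C^{-n}\theta_n^2\gtrsim C^{-n}q_{n+1}^{-2}.$$
If $\log q_n=O(n)$, then with $\nu=\nu(x,y)$ we have $|x-y|\gtrsim d_{\nu+1}(x)\gtrsim e^{-C\nu}$. Hence $\phi=\log h'$ is Hölder. This proves (4) and completes the proof of the Theorem. ∎
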